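\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\hght}{\operatorname{ht}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\length}{\ell}
\newcommand{\ehk}{\operatorname{e}_{HK}}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[A converse to Hilbert-Kunz semi-continuity]
{A converse to the upper semi-continuity of the Hilbert-Kunz multiplicity}
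\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine all stratifications that the Hilbert-Kunz multiplicity of an affine variety
over a perfect field can induce on a closed subscheme.
Its level sets form a recursively enumerable chain of closed sets, and every such chain occurs.
The same construction shows that every real number field is generated by the
Hilbert-Kunz multiplicity of a three-dimensional complete intersection over $\FF_p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}
Let $X$ be the spectrum of a Noetherian ring of characteristic $p > 0$.
To a point $x$ with local ring $(\mc O_x, \mf m_x)$ and a power $q$ of $p$ one attaches the number
\[
f_q(x) = \frac{\length\big(\mc O_x/\mf m_x^{[q]}\big)}{q^{\dim \mc O_x}}.
\]
These numbers were first studied by Kunz (\cite{Kunz1, Kunz2}).
Monsky (\cite{Monsky}) proved that they converge as $q$ grows, and the limit $\ehk(x)$ is the Hilbert-Kunz multiplicity.
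By a theorem of Watanabe and Yoshida (\cite{WY}), on a variety it equals $1$ exactly at the regular points.

An invariant of singularities divides a variety into strata, and one wants to know what they look like.
Answering a question of Enescu and Shimomoto (\cite{ES}), Smirnov proved in \cite{Smirnov} that
the \emph{level sets} $\{x \mid \ehk(x) \geq c\}$ are closed for a large class of locally equidimensional rings,
including the F-finite ones. See \cite{Polstra} and \cite{Lyu} for later work.
The Hilbert-Samuel multiplicity of a variety has finitely many level sets, but the Hilbert-Kunz multiplicity need not.
Using Monsky's computation for a pencil of quartics in characteristic two (\cite{MonskyQP}),
Smirnov showed in \cite{Equi} that it takes infinitely many values on the hypersurface of
Brenner and Monsky (\cite{BM}), and that its strata need not be locally closed.
This leaves the question of which stratifications are possible.

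We answer this question for the strata along any closed subscheme.
Let $Z$ be an affine scheme of finite type over a perfect field, and let $\mc C$ be a family
of closed subsets of $Z$ that contains $\emptyset$ and $Z$.
Our main result, Theorem~\ref{mainthm}, says that
\emph{$\mc C$ is the family of level sets cut out on $Z$ by the Hilbert-Kunz multiplicity of some variety $X \supseteq Z$
if and only if $\mc C$ is totally ordered by inclusion and an algorithm can list equations for its members.}
One can take $X$ to be a complete intersection and, if $Z$ is a smooth variety, to have dimension $\dim Z + 3$.
For instance, in every characteristic there is a fourfold over $\FF_p$ containing a line
on which the multiplicity exceeds its generic value exactly at the closed points of prime degree.

The computability condition disappears in the F-finite setting of \cite{Smirnov}.
Let $Z$ be affine of finite type over $\FF_p$, or over any finitely generated field.
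We show in Theorem~\ref{ffinite} that \emph{every upper semi-continuous function on $Z$ is, up to a strictly increasing
change of scale, the restriction of the Hilbert-Kunz multiplicity of an F-finite complete intersection domain.}
For such $Z$, semi-continuity is therefore the only constraint on the strata.

The construction also controls individual values.
Brenner (\cite{Brenner}) found irrational Hilbert-Kunz multiplicities, and Das, Landsittel, and Pham (\cite{DLP})
found ideals with transcendental multiplicity over uncountable fields.
Truong (\cite{Truong}) recently proved a conjecture of Monsky that gives hypersurfaces over $\FF_2$
with a quadratic irrational and with a transcendental multiplicity.
Theorem~\ref{values} shows that, up to a rational affine transformation, every real number computable in sublinear space
is the multiplicity of a three-dimensional complete intersection over any given $\FF_p$.
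This includes all real algebraic numbers, $\pi$, and $e$.

All three theorems come from one exact formula.
Let $P = p^4$. For a wide class of sequences of matrices $M_1, M_2, \ldots$ over a field we construct
a three-dimensional complete intersection whose Hilbert-Kunz multiplicity is a positive rational multiple of
\[
33 - \frac 16 \sum_{e \geq 1} \frac{\operatorname{rank} M_e}{P^{3e}}.
\]
The formula persists when the matrices depend on parameters.
The class consists of the sequences whose entries are computed by a finite automaton,
and it is large enough to simulate Turing machines.

Several ingredients come from elsewhere.
The link between automata and algebraic power series is due to Christol (\cite{Christol}).
Kedlaya (\cite{Kedlaya}) extended it to series with fractional exponents,
such as the Artin-Schreier series in \cite{Abhyankar}.
Writing a computation as a bordered matrix goes back to Valiant (\cite{Valiant}),
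and computing polynomials by products of elementary matrices to Ben-Or and Cleve (\cite{BC}).
Grabowski (\cite{Grabowski}) used Turing machines in a similar spirit to prescribe $\ell^2$-Betti numbers.

In Section~\ref{prelim} we fix the terminology and deduce from the estimates of \cite{Smirnov} that our conditions are necessary.
Section~\ref{formula section} proves the exact formula, and Section~\ref{machines} supplies the matrices to which it applies.
The main theorems are proved in Section~\ref{final}.

\section{Preliminaries}\label{prelim}
Rings are commutative, Noetherian, and of characteristic $p > 0$.
The letters $q$, $q'$, $Q$ denote powers of $p$.
A \emph{variety} is an integral affine scheme of finite type over a field.
For an ideal $I$ primary to the maximal ideal of a local ring $S$, we write
$\ehk(I) = \lim \length(S/I^{[q]})/q^{\dim S}$.

We use the following result of Smirnov.

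\begin{theorem}[\cite{Smirnov}]\label{usc}
The Hilbert-Kunz multiplicity is upper semi-continuous on the spectrum of a locally equidimensional F-finite ring.
If the ring is a domain, there is a constant $C$ such that $|f_q(x) - \ehk(x)| \leq C/q$ for all $q$ and all points $x$.
\end{theorem}

In \cite[Section~3]{Smirnov} the inequality is obtained on a nonempty open subset of each irreducible closed set,
and the form above follows by Noetherian induction. See also \cite{Polstra}.

\begin{definition}
Let $Z$ be the spectrum of a ring.
A \emph{chain} in $Z$ is a family of closed subsets that is totally ordered by inclusion and contains $\emptyset$ and $Z$.
The \emph{filtration} of a function $\varphi \colon Z \to \RR$ is the family of its level sets
$V_c = \{x \mid \varphi(x) \geq c\}$, $c \in \RR$.
If $Z$ is a closed subscheme of $X$, the \emph{Hilbert-Kunz filtration of $X$ along $Z$}
is the filtration of the function $x \mapsto \ehk(\mc O_{X,x})$ on $Z$.
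\end{definition}

Observe that $\varphi(x) < \varphi(x')$ if and only if some level set contains $x'$ but not $x$.
So two functions with the same filtration differ by a strictly increasing bijection between their sets of values.
We write $1_V$ for the indicator function of $V$.

\begin{lemma}\label{chains}
Let $Z$ be the spectrum of a ring.
\begin{enumerate}
\item If $\varphi$ is upper semi-continuous, then for every $c$ there is $\delta > 0$ with $V_{c - \delta} = V_c$.
The filtration of $\varphi$ is a countable chain.
\item Let $\mc C = \{Z_j \mid j \in \NN\}$ be a chain, let $\alpha \in \RR$, and let $\varepsilon_j > 0$ be summable.
Then the filtration of $\varphi = \alpha + \sum_j \varepsilon_j 1_{Z_j}$ is $\mc C$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Closed sets satisfy the descending chain condition.
Since $V_c = \bigcap_{c' < c} V_{c'}$, the first claim follows, and every level set occurs at a rational number.
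Likewise $V_c = \emptyset$ for large $c$. For small $c$, the set $V_c$ contains all generic points of $Z$, so it equals $Z$.

(2) The function $\psi(V) = \alpha + \sum_{Z_j \supseteq V} \varepsilon_j$ is strictly decreasing on $\mc C$,
and $\varphi(x)$ is its value at the smallest member containing $x$.
Hence $V = \{\varphi \geq \psi(V)\}$ for $V \in \mc C$, and every level set is a union of members of $\mc C$.
Level sets are closed, because $\varphi$ is a uniform limit of upper semi-continuous functions.
The finitely many generic points of a nonempty level set lie in a single member of the union, so the level set equals that member.
\end{proof}

\begin{definition}\label{re}
A family $\mc C$ of closed subsets of an affine scheme $Z$ is \emph{recursively enumerable}
if there are regular functions $a = (a_1, \ldots, a_l)$ on $Z$ and an algorithm that, given $j \in \NN$,
outputs generators of an ideal $\mf a_j \subseteq \FF_p[z_1, \ldots, z_l]$, such that
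\[
\mc C = \{V(\mf a_j(a)) \mid j \in \NN\}.
\]
\end{definition}

The $a_i$ may include constants from the ground field, so that field need not be countable.
By Kronecker's theorem, $\mf a_j$ has the same radical as an ideal with $l + 1$ generators.
Such generators can be found by exhaustive search, because radical membership is decidable.
Thus we may assume that all $\mf a_j$ are given by the same number of generators.

\begin{proposition}\label{necessary}
Let $X$ be a variety over a perfect field $k$ and let $Z$ be a closed subscheme.
Then the Hilbert-Kunz filtration of $X$ along $Z$ is a recursively enumerable chain.
\end{proposition}
\begin{proof}
It is a chain by Theorem~\ref{usc} and Lemma~\ref{chains}.
Let $S = k[t_1, \ldots, t_n]/(g_1, \ldots, g_m)$ be the coordinate ring of $X$, and let $d = \dim X$.
Since $k$ is perfect,
\[
S \otimes_{S^q} S \cong S[\tau_1, \ldots, \tau_n]/\big(\tau_1^q, \ldots, \tau_n^q,\, g_1(t + \tau), \ldots, g_m(t + \tau)\big).
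\]
The fiber of this $S$-module at a point $x$ has dimension
$\length(\mc O_x/\mf m_x^{[q]}) \cdot [k(x) : k(x)^q] = q^d f_q(x)$.
Let $a$ be the tuple formed by the $t_i$ and the coefficients of the $g_i$.
The module is presented by an explicit matrix of polynomials in $a$ over $\FF_p$.
Taking minors, we can compute equations for
\[
V_{q, c} = \{x \in Z \mid f_q(x) \geq c\}
\]
from $q$ and $c \in \QQ$.
We can also decide whether two such sets are equal.
Indeed, $Z$ and $a$ are defined over a finitely generated subfield of $k$,
and radical membership over such a field is decidable by Gr\"obner bases.

Let $V_c$ be the level sets of $\ehk$ on $Z$, and fix an integer $C$ as in Theorem~\ref{usc}. Then
\[
V_{c + 2C/q} \subseteq V_{q, c + C/q} \subseteq V_c \subseteq V_{q, c - C/q} \subseteq V_{c - 2C/q}.
\]
The algorithm runs through all pairs $(q, c)$ with $c \in \QQ$ and outputs $V_{q, c + C/q}$ whenever it equals $V_{q, c - C/q}$.
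Each output is a level set.
Conversely, by Lemma~\ref{chains}(1), each level set equals $V_c$ for all $c$ in some open interval.
For rational $c$ in that interval and large $q$ the five sets above coincide, so this level set is output.
\end{proof}

The next fact is standard, see \cite{Monsky} and \cite[Theorem~2.7]{WY}.

\begin{lemma}\label{finite}
Let $S \subseteq R$ be a module-finite extension of local domains of dimension $d$,
of rank $r$, and with the same residue field. Let $I \subset S$ be primary to the maximal ideal.
For any ideals $K_q \supseteq I^{[q]}$ of $S$,
\[
\length(R/K_qR) = r\,\length(S/K_q) + O(q^{d - 1}).
\]
In particular, $\ehk(IR) = r \ehk(I)$.
\end{lemma}
\begin{proof}
There are maps $S^r \to R$ and $R \to S^r$ whose cokernels have dimension less than $d$.
For such a cokernel $N$ we have $\length(N/K_qN) \leq \length(N/I^{[q]}N) = O(q^{d-1})$.
\end{proof}

Finally, let $M$ be a matrix over a regular ring $A$ and let $\mf q$ be a prime of height $h$. We define
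\[
\rk_{\mf q, q}(M) = q^{-h}\, \length\Big(\text{image of } M \otimes A_\mf q/\mf q^{[q]}A_\mf q\Big).
\]
This number is additive on direct sums. It depends only on the equivalence class of $M$,
that is, it is unchanged when $M$ is multiplied by invertible matrices.
By \cite{Kunz1}, the $q'$th power map of $A_\mf q$ is flat and base change along it multiplies lengths by $(q')^h$.
Hence $\rk_{\mf q, q}$ takes the value $m$ on the identity matrix of size $m$, and
\begin{equation}\label{frobrank}
\rk_{\mf q, qq'}\big(M^{[q']}\big) = \rk_{\mf q, q}(M),
\end{equation}
where $M^{[q']}$ is the entrywise power.

\section{An exact formula for Hilbert-Kunz multiplicity}\label{formula section}
In this section $A$ is a regular domain and
\[
T = A[su, sv, tu, tv] \subset A[s, t, u, v], \qquad \mf m = (su, sv, tu, tv).
\]
The ring $T$ is free over $A$ on the monomials $[a, b, c, d] = s^at^bu^cv^d$ with $a + b = c + d$.
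We call $a + b$ the degree of the monomial. Put
\[
J = (s^3u^3, s^3v^3, t^3u^3, t^3v^3), \qquad f = s^2tu^3, \qquad g = s^4u^2v^2.
\]

Fix $P = p^4$, so that $P \geq 16$. A \emph{word} is a finite string of the digits $0, \ldots, P - 1$.
Its \emph{value} is the integer it represents in base $P$, with the most significant digit first.
Let $W_e$ be the set of words of length $e$ in which the digit $P - 1$ occurs in the last position and nowhere else.
No word of $\bigcup_e W_e$ is a prefix of another one.

For words $w, w'$ of length $e$ with values $i, j$, set $q = P^e$ and
\[
\mu(w, w') = [q - 1 - i,\ i,\ j,\ q - 1 - j] \in \mf m^{q - 1}.
\]

\begin{definition}\label{sumdef}
A \emph{matrix sequence} is a sequence $(M_e)_{e \geq 1}$, where $M_e$ is a matrix with rows and columns indexed by $W_e$.
For a matrix sequence over $A$ and $Q = P^N$, put
\[
\phi_e = \sum_{w, w' \in W_e} M_e(w, w')\,\mu(w, w'), \qquad \Theta_Q = \sum_{e = 1}^N \phi_e^{Q/P^e}.
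\]
A \emph{sum} of the sequence is a pair $(R, \theta)$ with the following properties.
\begin{enumerate}
\item $R \supseteq T$ is a module-finite extension domain, and $A \to R/\sqrt{\mf mR}$ is an isomorphism.
\item $\theta \in R$ and $\theta^Q - \Theta_Q \in \mf m^{Q - 1}R$ for every $Q = P^N$.
\end{enumerate}
\end{definition}

One should think of $\theta$ as the series $\sum_e \phi_e^{1/P^e}$. Sums will be constructed in Section~\ref{machines}.
Here we compute the Hilbert-Kunz multiplicity of the ideal $(J, f + g\theta)$.

The ideal $J^{[Q]}$ is spanned by the monomials with $\max(a, b) \geq 3Q$ and $\max(c, d) \geq 3Q$.
Let $U_Q$ be the ideal spanned by the monomials with $a \geq Q$ or $b \geq 2Q$.

\begin{lemma}\label{monomials}
With this notation:
\begin{enumerate}
\item $(J^{[Q]} : f^Q) = \big((J^{[Q]} + g^QT) : f^Q\big) = U_Q$;
\item $g^Q\,\mf m^{Q - 1}\,U_Q \subseteq J^{[Q]}$;
\item the free $A$-modules $T/J^{[Q]}$ and $T/U_Q$ have ranks $36Q^3 - Q$ and $3Q^3$.
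\end{enumerate}
\end{lemma}
\begin{proof}
The monomial $f^Q[a, b, c, d] = [a + 2Q, b + Q, c + 3Q, d]$ is in $J^{[Q]}$ exactly when $a \geq Q$ or $b \geq 2Q$.
If it is divisible by $g^Q$, then $a \geq 2Q$. This proves (1).
The monomials on the left side of (2) have degree at least $6Q - 1$, and all such monomials lie in $J^{[Q]}$.

There are $\sum_{a, b < n}(a + b + 1) = n^3$ monomials with $a, b < n$, and as many with $c, d < n$.
Both conditions hold for $(2n^3 + n)/3$ monomials.
Taking $n = 3Q$ gives the first rank. The second is $\sum_{a < Q,\, b < 2Q}(a + b + 1) = 3Q^3$.
\end{proof}

\begin{lemma}[Key lemma]\label{keylemma}
Let $Q = P^N$. In the monomial bases, the $A$-linear map
\[
U_Q \xrightarrow{\ g^Q\Theta_Q\ } T/J^{[Q]}
\]
is the direct sum of a zero map and, for each $e \leq N$, of $\binom{q' + 1}{3}$ copies of $M_e^{[q']}$, where $q' = Q/P^e$.
\end{lemma}
\begin{proof}
Let $w, w' \in W_e$ have values $i, j$, and put $q = P^e$ and $q' = Q/q$.
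The corresponding term of $g^Q\Theta_Q$ is $M_e(w, w')^{q'}$ times the monomial
\[
m = \big[5Q - (i + 1)q',\ iq',\ 2Q + jq',\ 3Q - (j + 1)q'\big].
\]
Let $[a, b, c, d] \in U_Q$. The first exponent of $m$ is at least $4Q$.
Hence $m \cdot [a, b, c, d] \notin J^{[Q]}$ if and only if
\[
c \leq Q - jq' - 1 \quad\text{and}\quad d \leq (j + 1)q' - 1.
\]
These inequalities give $a + b \leq Q + q' - 2 < 2Q$, so membership in $U_Q$ forces $a \geq Q$.
Therefore the monomials of $U_Q$ that are not sent to zero by $m$ are exactly
\[
X_{w'}(\nu) = \big[Q + \nu_1,\ \nu_2,\ Q - jq' - 1 - \nu_3,\ (j + 1)q' - 1 - \nu_4\big],
\]
where $\nu \in \NN^4$ and $\nu_1 + \nu_2 + \nu_3 + \nu_4 = q' - 2$.
All exponents are nonnegative because $0 \leq j < q$, and there are $\binom{q' + 1}{3}$ such vectors $\nu$.
The product $m X_{w'}(\nu)$ equals
\[
Y_w(\nu) = \big[6Q - (i + 1)q' + \nu_1,\ iq' + \nu_2,\ 3Q - 1 - \nu_3,\ 3Q - 1 - \nu_4\big],
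\]
which does not depend on $w'$.

The last exponent of $X_{w'}(\nu)$, divided by $Q$, lies in $[j/q, (j + 1)/q)$.
The second exponent of $Y_w(\nu)$, divided by $Q$, lies in $[i/q, (i + 1)/q)$.
Distinct words of $\bigcup_e W_e$ give disjoint intervals, since neither is a prefix of the other.
So, as $e$, the word, and $\nu$ vary, the monomials $X_{w'}(\nu)$ are pairwise distinct, and so are the $Y_w(\nu)$.
Thus the map is
\[
X_{w'}(\nu) \mapsto \sum_{w \in W_e} M_e(w, w')^{q'}\,Y_w(\nu) \qquad (w' \in W_e),
\]
and it sends all other monomials of $U_Q$ to zero.
\end{proof}

\begin{theorem}\label{formula}
Let $(R, \theta)$ be a sum of a matrix sequence $(M_e)$ over $A$.
Let $r$ be the rank of $R$ over $T$, and put $I = (J, f + g\theta)R$.
For $\mf q \in \Spec A$, let $\mf Q = \mf qR + \sqrt{\mf mR}$. Then
\[
\ehk\big((\mf q + I)R_{\mf Q}\big) = r\Big(33 - \frac 16 \sum_{e \geq 1} \frac{\rk_{\mf q, P^e}(M_e)}{P^{3e}}\Big).
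\]
\end{theorem}
\begin{proof}
We may assume that $A$ is local of dimension $h$ with maximal ideal $\mf q$.
The ideal $\mf Q$ is the only prime of $R$ over $\mf qT + \mf m$, its height is $h + 3$, and its residue field is $A/\mf q$.
The quotients below are supported at these primes, so their lengths over $A$, $T$, and $R$ agree.

For $Q = P^N$ put $L = J^{[Q]} + \mf q^{[Q]}T$ and $U = U_Q + \mf q^{[Q]}T$, and consider the ideals
\[
K = \big(LR :_R (f + g\theta)^Q\big), \qquad K_0 = \{x \in U \mid g^Q\Theta_Q\, x \in L\}.
\]
Note that $L \subseteq K_0$ and
\begin{equation}\label{difference}
\length\big(R/(\mf q + I)^{[Q]}\big) = \length(R/LR) - \length(R/K).
\end{equation}

First we compare $K$ with $K_0R$.
Write $\theta^Q = \Theta_Q + \delta$ with $\delta \in \mf m^{Q - 1}R$, so that
\[
(f + g\theta)^Q = f^Q + g^Q\Theta_Q + g^Q\delta.
\]
By Lemma~\ref{monomials}, each of the three terms multiplies $K_0$ into $LR$. Hence $K_0R \subseteq K$.

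Conversely, let $\psi \colon R \to T$ be $T$-linear and let $x \in K$.
Then $f^Qx \in (L + g^QT)R$, so $f^Q\psi(x) \in L + g^QT$.
Comparing coefficients of monomials and using Lemma~\ref{monomials}(1), we get $\psi(x) \in U$.
Thus $\psi(K) \subseteq U$.
Since $K$ is an ideal of $R$, it follows that $\psi(\delta x) \in \mf m^{Q - 1}U$.
So both $f^Q\psi(x)$ and $g^Q\psi(\delta x)$ lie in $L$.
Applying $\psi$ to $(f + g\theta)^Qx \in LR$ now gives $g^Q\Theta_Q\psi(x) \in L$. We have shown that $\psi(K) \subseteq K_0$.

Choose a free $T$-submodule $F \subseteq R$ and $0 \neq c \in T$ with $cR \subseteq F$. This choice does not depend on $Q$.
The coordinates of $cx$ in a basis of $F$ are $T$-linear functions of $x$, so $cK \subseteq K_0R$.
The kernel and the cokernel of multiplication by $c$ on $R/K_0R$ have the same length. Therefore
\[
\length(K/K_0R) \leq \length\big(R/(K_0, c)R\big) \leq \length\big(R/(L, c)R\big) = O(Q^{h + 2}).
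\]
By (\ref{difference}) and Lemma~\ref{finite},
\[
\length\big(R/(\mf q + I)^{[Q]}\big) = r\big(\length(T/L) - \length(T/U) - \length(U/K_0)\big) + O(Q^{h + 2}).
\]

Lemma~\ref{monomials}(3) gives $\length(T/L) - \length(T/U) = Q^h(33Q^3 - Q)$.
The module $U/K_0$ is the image of the map of Lemma~\ref{keylemma} reduced modulo $\mf q^{[Q]}$. So, by (\ref{frobrank}),
\[
\length(U/K_0) = Q^h \sum_{e = 1}^N \binom{Q/P^e + 1}{3} \rk_{\mf q, P^e}(M_e).
\]
The binomial coefficient divided by $Q^3$ is at most $1/(6P^{3e})$ and tends to this number as $Q \to \infty$.
Since $\rk_{\mf q, P^e}(M_e) \leq P^e$, we may divide by $Q^{h + 3}$ and pass to the limit term by term.
\end{proof}

To turn $\mf q + I$ into a prime ideal, we pass to the subring generated by the five generators of $I$.
A similar step is used in \cite[Lemma~7.7]{Asgharzadeh}.

\begin{definition}
A \emph{threefold over $A$} is a domain
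\[
B = A[x_1, x_2, x_3, x_4, y]/(x_1x_4 - x_2x_3,\ G),
\]
where $G$ is monic in $y$ and lies in $\mf p = (x_1, \ldots, x_4, y)$.
Thus $B$ is a complete intersection and $B/\mf p = A$.
For $\mf q \in \Spec A$, we write $e_B(\mf q)$ for the Hilbert-Kunz multiplicity of the local ring $B_{\mf q + \mf p}$.
\end{definition}

\begin{corollary}\label{ci}
If a matrix sequence $(M_e)$ over $A$ has a sum, then there is a threefold $B$ over $A$ such that, for all $\mf q \in \Spec A$,
\[
e_B(\mf q) = \frac{\deg_y G}{27}\Big(33 - \frac 16 \sum_{e \geq 1} \frac{\rk_{\mf q, P^e}(M_e)}{P^{3e}}\Big).
\]
\end{corollary}
\begin{proof}
Let $x_1, \ldots, x_4$ be the generators of $J$ and let $y = f + g\theta$.
The ring $T' = A[x_1, \ldots, x_4]$ is isomorphic to $T$, so it is a normal domain defined by the relation $x_1x_4 = x_2x_3$.
The extension $T' \subseteq T$ is finite of rank $27$, the index of the exponent lattices.

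Let $B = T'[y] \subseteq R$. By normality, the minimal polynomial $G$ of $y$ has coefficients in $T'$ and presents $B$ over $T'$.
The elements $x_i$ and $y$ map to zero in $R/\sqrt{\mf mR} = A$, so $G \in \mf p$.
The extension $B \subseteq R$ is finite of rank $27r/\deg_y G$.
The only prime over $\mf q + \mf p$ is $\mf Q$, the residue fields agree, and $\mf pR = I$.
Now apply Lemma~\ref{finite} and Theorem~\ref{formula}.
\end{proof}

\section{Matrix sequences given by machines}\label{machines}
In this section we show that a matrix sequence computed by a finite automaton has a sum,
and that such sequences can simulate Turing machines.
We continue to assume that $A$ is a regular domain.
Let $\Gamma = \FF_p[z, z']$ be a polynomial ring in two finite, possibly empty, tuples of variables.
Let $a$ and $b$ be tuples of elements of $A$ of the same lengths as $z$ and $z'$.
We will substitute powers of $a$ for $z$, and $b$ for $z'$. The tuple $b$ is needed only for Theorem~\ref{ffinite}.

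\begin{definition}
Let $(M_e)$ be a matrix sequence over $\Gamma$. Set $M_e(w, w') = 0$ if the words $w, w'$ have length $e$ but are not both in $W_e$.
The sequence is \emph{automatic} if there are a finite set $S$, an element $\sigma_0 \in S$,
maps $\sigma \mapsto \sigma \cdot (i, j)$ from $S$ to $S$ for all pairs of digits, and a map $o \colon S \to \Gamma$, such that
\[
M_e(w, w') = o\big(\sigma_0 \cdot (w, w')\big)
\]
for all words $w, w'$ of length $e$. Here $(w, w')$ acts one pair of digits at a time, from left to right.
\end{definition}

\begin{proposition}\label{sumexists}
If $(M_e)$ is an automatic sequence over $\Gamma$, then the sequence $\big(M_e(a^{P^e}, b)\big)$ over $A$ has a sum.
\end{proposition}
\begin{proof}
Write $o = \sum_\iota z^\iota o_\iota$, a finite sum over monomials in $z$, with $o_\iota \colon S \to \FF_p[z']$.
Substitute $b$ for $z'$, so that $o_\iota$ takes values in $A$.
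Adjoin to $T$ elements $\theta_{\iota, \sigma}$ subject to the equations
\begin{equation}\label{AS}
\theta_{\iota, \sigma}^P = \sum_{i, j = 0}^{P - 1} \mu(i, j)\Big(o_\iota\big(\sigma \cdot (i, j)\big) + \theta_{\iota, \sigma \cdot (i, j)}\Big).
\end{equation}
The right sides have degree at most one in the new variables. So the resulting algebra is free over $T$,
with a basis of monomials whose exponents are less than $P$.
Let $R$ be its quotient by a minimal prime. By flatness this prime contracts to zero in $T$,
so $R$ is a module-finite extension domain of $T$.
By (\ref{AS}), all $\theta_{\iota, \sigma}$ lie in $\sqrt{\mf mR}$. Thus $A \to R/\sqrt{\mf mR}$ is surjective,
and it is injective by lying over.

Put $\phi_{\iota, e} = \sum o_\iota(\sigma_0 \cdot (w, w'))\,\mu(w, w')$, summed over all pairs of words of length $e$.
We claim that, for $Q = P^N$,
\[
\theta_{\iota, \sigma_0}^Q = \sum_{e = 1}^N \phi_{\iota, e}^{Q/P^e} + \sum_{w, w'} \mu(w, w')\,\theta_{\iota, \sigma_0 \cdot (w, w')},
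\]
where $w, w'$ run over the words of length $N$.
For $N = 1$ this is (\ref{AS}). For the induction step, raise both sides to the power $P$, apply (\ref{AS}),
and use the identity $\mu(w, w')^P\mu(i, j) = \mu(wi, w'j)$.

The last sum lies in $\mf m^{Q - 1}R$.
The element $\phi_e$ attached to $M_e(a^{P^e}, b)$ is $\sum_\iota a^{\iota P^e}\phi_{\iota, e}$.
Hence $\theta = \sum_\iota a^\iota\theta_{\iota, \sigma_0}$ satisfies Definition~\ref{sumdef}.
\end{proof}

\begin{definition}
A \emph{program} is a deterministic one-tape Turing machine with three tape symbols, one of them blank,
together with an $m \times m$ matrix $L_\sigma$ over $\Gamma$ for each state $\sigma$.
The machine runs on a tape of $n \geq 1$ cells, whose ends it can detect and does not cross.
One state is the halting state. Once there, the machine does nothing forever, and the matrix of this state is the identity.

Start the machine in its initial state on the first cell of a blank tape, and let $\sigma(0), \sigma(1), \ldots$ be its successive states.
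If $\sigma(2^n - 1)$ is the halting state, we say that the program \emph{halts on $n$}, and its \emph{output} is
\[
H_n = L_{\sigma(2^n - 2)} \cdots L_{\sigma(1)}L_{\sigma(0)}.
\]
Otherwise the output is $H_n = 0$.
\end{definition}

\begin{lemma}\label{simulation}
For every program there are positive integers $\lambda, \kappa$ and an automatic sequence $(M_e)$ over $\Gamma$ such that
$M_e = 0$ for $e \leq \lambda$, and $M_{n + \lambda}$ is equivalent to the direct sum of $H_n$,
an identity matrix of size $\kappa n6^n$, and a zero matrix.
\end{lemma}
\begin{proof}
A \emph{configuration} consists of a state, the contents of the $n$ cells, the position of the head,
and a clock reading between $0$ and $2^n - 1$. There are $n6^n$ configurations with a given state.
If the clock of $x$ is less than $2^n - 1$, let $x^+$ be obtained by performing one step and advancing the clock by one.
Let $x_0$ be the initial configuration, with clock $0$.

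Let $F$ be the direct sum of copies $x \otimes \Gamma^m$ of $\Gamma^m$, one for each configuration $x$.
Its rank is $\kappa n6^n$, where $\kappa$ is $m$ times the number of states. We define three maps.
\begin{itemize}
\item $D \colon F \to F$ sends $x \otimes \xi$ to $x^+ \otimes L_\sigma\xi$, where $\sigma$ is the state of $x$.
If the clock of $x$ is $2^n - 1$, it sends $x \otimes \xi$ to zero.
\item $U \colon \Gamma^m \to F$ sends $\xi$ to $x_0 \otimes \xi$.
\item $V \colon F \to \Gamma^m$ sends $x \otimes \xi$ to $\xi$ if $x$ has the halting state and clock $2^n - 1$, and to zero otherwise.
\end{itemize}
Because of the clock, $D$ is nilpotent and $V(1 - D)^{-1}U = VD^{2^n - 1}U = H_n$. Hence the matrix
\begin{equation}\label{bordered}
\begin{pmatrix} 1 - D & U \\ -V & 0 \end{pmatrix}
\end{equation}
is equivalent to $1_F \oplus H_n$.

Next we label the basis of $F \oplus \Gamma^m$ by words of $W_{n + \lambda}$.
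The label of a basis vector of $F$ has three parts.
First come $\lambda - 1$ binary digits that record the state and the index in $\Gamma^m$.
Then come $n$ digits between $0$ and $11$. The $i$th of them records the symbol in the $i$th cell,
whether the head is there, and the $i$th binary digit of the clock. The last digit is $P - 1$.
The basis vectors of the extra summand $\Gamma^m$ get unused binary prefixes, followed by $n$ zeros and $P - 1$.
This is possible with $\lambda$ independent of $n$. Let $M_{n + \lambda}$ be the matrix (\ref{bordered}), extended by zeros.

An automaton reading two words can store their prefixes and check that they are labels.
It can recognize $x_0$, a clock consisting of ones, and equality of configurations.
It can also check whether one configuration is the successor of the other.
Indeed, the tape and head data must agree except in the cells at or next to the head, where the transition rule applies.
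The clocks must have the form $\omega 01 \cdots 1$ and $\omega 10 \cdots 0$ with a common string $\omega$.
These finitely many checks, together with the prefixes, determine the matrix entry. So $(M_e)$ is automatic.
\end{proof}

\begin{theorem}\label{realization}
For every program with outputs $H_n$ there are a threefold $B$ over $A$, an integer $\lambda > 0$,
and rational numbers $\alpha$ and $\beta > 0$ such that, with $q_n = P^{n + \lambda}$,
\[
e_B(\mf q) = \alpha - \beta\sum_{n \geq 1} P^{-3n}\rk_{\mf q, q_n}\big(H_n(a^{q_n}, b)\big)
\quad \text{for all } \mf q \in \Spec A.
\]
\end{theorem}
\begin{proof}
Combine Lemma~\ref{simulation}, Proposition~\ref{sumexists}, and Corollary~\ref{ci}.
Equivalence of matrices is preserved by substitution.
The identity blocks contribute a rational constant, since $\sum_n n6^nP^{-3n}$ is rational.
\end{proof}

To write programs we use two standard facts.
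Any algorithm can be run on one tape with three symbols, at the cost of a constant factor in space and a polynomial increase in time.
Also, the machine can find $n$ in binary, in polynomial time, by carrying a counter along the tape.
If it runs out of room, we let it enter an endless loop.
Every state has the identity matrix unless we say otherwise.

\begin{corollary}\label{ideals}
Let $\mf a_j \subseteq \Gamma$, $j \in \NN$, be ideals given by a fixed number of generators that an algorithm computes from $j$.
Then there are a threefold $B$ over $A$, a constant $\alpha \in \RR$, a set $\mc N$ of positive integers,
a surjection $j \colon \mc N \to \NN$, powers $q_n > j(n)$ of $p$, and summable weights $\varepsilon_n > 0$, such that
\[
e_B(\mf q) = \alpha + \sum_{n \in \mc N} \varepsilon_n\,
\frac{\length\Big(A_\mf q/\big(\mf q^{[q_n]} + \mf a_{j(n)}(a^{q_n}, b)\big)A_\mf q\Big)}{q_n^{\hght \mf q}}
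\]
for all $\mf q \in \Spec A$.
\end{corollary}
\begin{proof}
Choose $m \geq 3$ such that each ideal is given by $m - 1$ generators.
Let $E_{ik}(\gamma)$, $i \neq k$, be the elementary $m \times m$ matrices.
We have $E_{ik}(\gamma + \gamma') = E_{ik}(\gamma)E_{ik}(\gamma')$ and $E_{ik}(\gamma)^p = 1$.
Also, $E_{ik}(\gamma\gamma')$ is the commutator of $E_{il}(\gamma)$ and $E_{lk}(\gamma')$ for distinct $i, k, l$.
So every $E_{ik}(\gamma)$ is an explicit product of the finitely many elementary matrices whose entry is $1$ or a variable.
Let $\Pi$ be the projection onto the first coordinate. If $\gamma_2, \ldots, \gamma_m$ generate $\mf a_j$, then
\[
C_j = \Pi\, E_{12}(\gamma_2) \cdots E_{1m}(\gamma_m)\,(1 - \Pi)
\]
has first row $(0, \gamma_2, \ldots, \gamma_m)$, and its other rows are zero.
Thus $C_j$ is a computable product of matrices from a fixed finite set.

Consider the following program. It finds the exponent $j(n)$ of $2$ in $n$ and computes the factorization of $C_{j(n)}$.
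Then it passes, in the required order, through states carrying the factors, and halts.
For fixed $j(n)$, the work after the first step needs time and space independent of $n$.
Hence $j$ is surjective on the set $\mc N$ of those $n$ on which the program halts.
The output is $C_{j(n)}$ for $n \in \mc N$ and zero otherwise.

If the only nonzero row of a matrix over $A$ generates an ideal $\mf a$, then $\rk_{\mf q, q}$ takes the value
$1 - \length\big(A_\mf q/(\mf q^{[q]} + \mf a)A_\mf q\big)/q^{\hght \mf q}$ on it.
The claim now follows from Theorem~\ref{realization}, with $\varepsilon_n = \beta P^{-3n}$.
\end{proof}

\section{Proof of the main results and concluding remarks}\label{final}

\begin{theorem}\label{mainthm}
Let $Z$ be an affine scheme of finite type over a perfect field $k$ of characteristic $p > 0$,
and let $\mc C$ be a family of closed subsets of $Z$. The following are equivalent:
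\begin{enumerate}
\item $\mc C$ is the Hilbert-Kunz filtration along $Z$ of some $k$-variety $X$ that contains $Z$ as a closed subscheme;
\item $\mc C$ is a recursively enumerable chain.
\end{enumerate}
In this case $X$ can be taken to be a complete intersection.
If $Z$ is a smooth variety, $X$ can be taken to be cut out by two equations in $Z \times \Aff^5$, with $Z$ embedded as $Z \times \{0\}$.
\end{theorem}
\begin{proof}
Proposition~\ref{necessary} shows that (1) implies (2).

Assume (2), and let $a$ and $\mf a_j$ be as in Definition~\ref{re}.
Embed $Z$ as a closed subscheme of $\Spec A$, where $A$ is a polynomial ring over $k$.
If $Z$ is a smooth variety, we may take $\Spec A = Z$ instead.
Lift $a$ to $A$. Append equations of $Z$ to the tuple $a$, and append the corresponding new variables to each $\mf a_j$.
Now the members of $\mc C$ are the subsets $Z_j = V(\mf a_j(a))$ of $\Spec A$.

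Apply Corollary~\ref{ideals} with $b$ empty.
Since $\mf a_j$ is defined over $\FF_p$, we have $\mf a_j(a^q) = \mf a_j(a)^{[q]}$.
This ideal is contained in $\mf q^{[q]}$ if $\mf q \in Z_j$, and it generates the unit ideal of $A_\mf q$ otherwise. Therefore
\begin{equation}\label{indicator}
e_B = \alpha + \sum_{n \in \mc N} \varepsilon_n 1_{Z_{j(n)}}
\end{equation}
on $\Spec A$. Every $Z_j$ occurs in this sum.
By Lemma~\ref{chains}(2), the Hilbert-Kunz filtration of $X = \Spec B$ along $Z$ is $\mc C$.
\end{proof}

\begin{example}\label{jumps}
Let $Z$ be a variety over a perfect field, and let $\{Y_0, Y_1, \ldots\}$ be a recursively enumerable family of proper closed subsets.
Apply the theorem to the chain formed by $\emptyset$, $Z$, and the sets $Y_0 \cup \cdots \cup Y_j$.
The resulting multiplicity exceeds its value at the generic point of $Z$ exactly on $\bigcup_j Y_j$.
For $Z = \Aff^1_{\FF_p}$ this union can be the set of closed points whose degree lies in any prescribed recursively enumerable set,
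and $X$ has dimension four.
\end{example}

\begin{example}\label{ordinals}
It is noted in \cite{Smirnov} that the values of the Hilbert-Kunz multiplicity on a variety satisfy the ascending chain condition.
So they are well-ordered when listed in decreasing order. The order type can be large.

Let $\pi_0, \pi_1, \ldots$ be an effective list of the monic irreducible polynomials over $\FF_p$.
For $n \geq 1$ and $i \in \NN^n$ put
\[
Z_i = \bigcup_{l = 1}^n\ \bigcup_{j < i_l} V\big(\pi_{i_1}(z_1), \ldots, \pi_{i_{l - 1}}(z_{l - 1}), \pi_j(z_l)\big) \subset \Aff^n_{\FF_p}.
\]
If $i < i'$ lexicographically, then $Z_i \subseteq Z_{i'}$.
The inclusion is strict, because $V(\pi_{i_1}(z_1), \ldots, \pi_{i_n}(z_n))$ lies in $Z_{i'}$ and misses $Z_i$.
Hence there is a variety of dimension $n + 3$ over $\FF_p$ whose Hilbert-Kunz multiplicities
contain a decreasing family of order type $\omega^n$.
\end{example}

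In an F-finite ring we can use a power series to tell the program which closed sets are wanted.

\begin{theorem}\label{ffinite}
Let $Z$ be an affine scheme of finite type over a finitely generated field $k$ of characteristic $p > 0$.
A family $\mc C$ of closed subsets of $Z$ is the Hilbert-Kunz filtration along $Z$ of the spectrum of some F-finite domain
if and only if it is a countable chain. The domain can be taken to be a complete intersection.

In particular, for every upper semi-continuous function $\varphi$ on $Z$ there is such a domain for which
\[
\ehk(x) < \ehk(x') \iff \varphi(x) < \varphi(x') \qquad \text{for all } x, x' \in Z.
\]
\end{theorem}
\begin{proof}
By Theorem~\ref{usc} and Lemma~\ref{chains}(1), it suffices to realize a given countable chain $\mc C$.
Embed $Z$ in $\Spec A_0$, where $A_0$ is a polynomial ring over $k$.
Let $a = (a_1, \ldots, a_l)$ consist of the variables of $A_0$ and generators of the field $k$.
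Let $\mf b_0, \mf b_1, \ldots$ be the ideals given by an effective list of all $(l + 1)$-tuples in $\FF_p[z_1, \ldots, z_l]$.
By clearing denominators and using Kronecker's theorem, we see that every closed subset of $\Spec A_0$
is one of the sets $Y_i = V(\mf b_i(a))$. Put
\[
E = \{i \mid Y_i \in \mc C\}, \qquad A = A_0[[\tau]], \qquad \zeta = \sum_{i \in E} \tau^i, \qquad b = (\tau, \zeta).
\]
The ring $A$ is an F-finite regular domain.

List the monic polynomials in one variable over $\FF_p$ effectively as $\gamma_0, \gamma_1, \ldots$, in order of degree.
For $i = \deg \gamma_j$, which is at most $j$, set
\[
\mf a_j = \big((z_1')^{i + 1},\ z_2' - \gamma_j(z_1')\big) + (z_1')^i\,\mf b_i.
\]
This sequence is computable, since it does not involve $\mc C$. Let $B$ be given by Corollary~\ref{ideals}.
It is an F-finite complete intersection domain.

Let $\mf q = \mf q_0A + (\tau)$ with $\mf q_0 \in \Spec A_0$. Consider a term of the sum in Corollary~\ref{ideals},
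and write $j = j(n)$, $i = \deg \gamma_j$, and $q = q_n > i$. We have
\[
A_\mf q/\mf q^{[q]} = \big((A_0)_{\mf q_0}/\mf q_0^{[q]}\big)[\tau]/(\tau^q).
\]
If $\zeta - \gamma_j(\tau)$ has order $i' \leq i$, then $\mf a_j(a^q, b) = (\tau^{i'})$.
The term is then $\varepsilon_n i'/q$, which does not depend on $\mf q_0$.
Otherwise $\mf a_j(a^q, b) = (\tau^{i + 1}) + \tau^i\mf b_i(a)^{[q]}$, and the term is $\varepsilon_n\big(i + 1_{Y_i}(\mf q_0)\big)/q$.

The second case occurs for some monic polynomial of degree $i$ if and only if $i \in E$.
So on $\Spec A_0 = V(\tau)$ the function $e_B$ is a constant plus $\sum_{i \in E}\varepsilon_i'1_{Y_i}$,
with summable weights $\varepsilon_i' > 0$. Lemma~\ref{chains}(2) finishes the proof.
\end{proof}

We turn to individual values.
Say that a real number $\xi$ is \emph{computable in sublinear space} if some algorithm, given $n$,
prints on a write-only tape an integer within distance $1$ of $p^n\xi$, using $o(n)$ bits of working memory.

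Sums, iterated products, and quotients of integers can be computed in logarithmic space (\cite{HAB}).
It follows that $\pi$ and $e$ are computable in sublinear space, by summing $O(n)$ terms of their usual rapidly convergent series.
So is every real algebraic number, since $O(\log n)$ steps of Newton's method can be composed in space $O(\log^2 n)$.

\begin{theorem}\label{values}
Let $p$ be any prime and let $\xi \in \RR$ be computable in sublinear space.
Then there is a three-dimensional domain
\[
\FF_p[x_1, x_2, x_3, x_4, y]/(x_1x_4 - x_2x_3,\ G)
\]
whose Hilbert-Kunz multiplicity at the origin is $\alpha - \beta\xi$, with $\alpha, \beta \in \QQ$ and $\beta > 0$.
In particular, every real number field is generated over $\QQ$ by one such multiplicity.
\end{theorem}
\begin{proof}
Put $D = P^3 = p^{12}$, and let $c_n$ be the integer printed on input $12n$.
The integers $d_n = c_n - Dc_{n - 1}$ satisfy
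\[
|d_n| \leq D + 1, \qquad \xi = c_0 + \sum_{n \geq 1} d_nD^{-n}.
\]
The residues of $c_n$ and $c_{n - 1}$ modulo $2D + 3$ determine $d_n$, and they can be tracked as the digits are printed.
So $d_n$ is computable in space $o(n)$, and hence in time $2^{o(n)}$.

Take $A = \Gamma = \FF_p$ and $m = 2D + 2$. Consider the program that computes $d_n$,
passes once through a state carrying a diagonal matrix of rank $D + 1 + d_n$, and halts.
It halts on all large $n$. Therefore $\sum_n D^{-n}\operatorname{rank} H_n$ differs from $\xi$ by a rational number.
Now apply Theorem~\ref{realization}.
\end{proof}

\begin{remark}\label{top}
If we do not ask for a complete intersection in Theorem~\ref{mainthm}, we can make $Z$ itself a level set of $X$.
Then $\mc C$ is exactly the family of level sets of $X$ above some threshold.

Keep the notation of the proof, and let $R$ and $I$ be the ring and the ideal from which $B$ was obtained.
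For a power $q_0$ of $p$, put $B' = A + I^{[q_0]} \subseteq R$.
Then $R$ is finite and birational over $B'$, and $B'$ is of finite type over $k$ by the Artin-Tate lemma.
We have $B'/I^{[q_0]} = A$, and the complement of $\Spec A$ in $\Spec B'$ is isomorphic to $\Spec R \setminus V(I)$.
On this complement the multiplicity is bounded independently of $q_0$.

At $\mf q \in \Spec A$ the multiplicity is $\ehk((\mf q + I^{[q_0]})R_{\mf Q})$, by Lemma~\ref{finite}.
Taking $q_0$th roots identifies the ideal $\mf qR + I^{[q_0]}$ with $(\mf q^{1/q_0} + I)R^{1/q_0}$.
The pair $(R^{1/q_0}, \theta)$ is a sum of the same matrix sequence over $A^{1/q_0}$, and its rank is $q_0^3r$.
Since $b$ is empty, (\ref{frobrank}) shows that the ranks in Theorem~\ref{formula} are ordinary ranks over the residue field,
so they do not change. Hence the multiplicity of $B'$ along $\Spec A$ is $q_0^3$ times a fixed positive multiple of
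the function (\ref{indicator}). That function is positive and is larger on $Z$ than off $Z$.
So $X = \Spec B'$ has the required property for large $q_0$.
\end{remark}

\begin{remark}
Theorems~\ref{mainthm} and~\ref{ffinite} prescribe the strata and their order, but not the values taken on them.
Similarly, Theorem~\ref{values} does not determine the set of all multiplicities of varieties over $\FF_p$.
Some hypothesis on complexity is needed there: by Theorem~\ref{usc},
the multiplicity at a closed point can be computed to within $p^{-n}$ in time $2^{O(n)}$.
Finally, our construction gives no control over normality.
We do not know whether the same chains occur for strongly F-regular varieties, or for the F-signature.
\end{remark}

\end{document}
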